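\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[margin=1.5in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\rc}{\rho_c}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Monotonicity in the dissipation for activated random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any finite directed graph, diverting edges to the sink stochastically decreases the number of particles that activated random walk leaves behind. This answers a question of Forien and shows that the stationary particle count is superadditive in every dimension. The inequality behind the proof also yields the density conjecture with bulk dissipation on every infinite transitive graph, amenable or not.
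\end{abstract}

\maketitle

\section{Introduction}

A slowly loaded fault or snowfield stores what it is given and then sheds it in bursts of every size. Bak, Tang, and Wiesenfeld proposed that the balance between loading and loss is what holds such systems near a critical point \cite{BTW87}. One would expect a system that loses material more easily to store less of it. But in a sandpile a particle that is not lost can return and set off an avalanche that removes many others, so even this basic comparison is in doubt.

We settle it for \emph{activated random walk} (ARW). In this model each particle is either active or sleeping. Active particles jump at rate~$1$. One that has a site to itself goes to sleep at rate $\lambda\in(0,\infty)$, and it stays put until another particle lands on it.

Let $V$ be a finite set of sites and $P$ a substochastic matrix on $V$. A particle jumping from $x$ lands at $y$ with probability $P(x,y)$, and with the remaining probability it goes to a sink and is lost. We always assume that the sink can be reached from every site. Started from a configuration $\sigma\in\NN^V$ of active particles, where $\NN=\{0,1,\ldots\}$, the system eventually \emph{stabilizes}, with every surviving particle asleep. Let $N_P(\sigma)$ be the number of survivors.

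The \emph{driven-dissipative chain} repeatedly adds an active particle at a uniformly random site and stabilizes. Levine and Liang showed that its stationary distribution is the law of the stabilization of $\1$, the configuration with one active particle per site \cite{LL21}. Thus $N_P(\1)$ is the stationary particle count.

Forien asked whether diverting an edge of a directed graph to the sink always decreases the number of survivors in distribution, and whether the stationary count is superadditive beyond dimension one \cite[Section~2.5]{For25}. The answer to both questions is yes. We write $\preceq$ for stochastic domination.

\begin{thm}\label{thm:divert}
Suppose that $P'(x,y)\leq P(x,y)$ for all $x,y\in V$. Then for every sleep rate and every configuration $\sigma$ of active particles,
\[
  N_{P'}(\sigma)\preceq N_P(\sigma).
\]
\end{thm}

No symmetry or reversibility is assumed. For $\Lambda\subseteq V$, let $N_\Lambda$ denote the stationary count for the restriction of $P$ to $\Lambda$, so that particles are lost when they leave $\Lambda$.

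\begin{cor}\label{cor:super}
If $\Lambda_1,\ldots,\Lambda_k$ are disjoint subsets of $\Lambda$, then
\[
  N_{\Lambda_1}+\cdots+N_{\Lambda_k}\preceq N_\Lambda,
\]
where the summands on the left are independent.
\end{cor}

Our main application is to the \emph{density conjecture}, which equates the stationary density under weak dissipation with the critical density of the conservative system. Let $G$ be an infinite, connected, locally finite, vertex-transitive graph, and let the particles perform simple random walk. The conservative system on $G$ \emph{fixates} if each site sees only finitely many jumps, and otherwise it \emph{stays active}.

If $G$ is nonamenable, a positive fraction of any finite set lies on its boundary, so sinks at the boundary are never a weak perturbation. We therefore use \emph{bulk dissipation}, a standard alternative in the physics literature \cite{VZ98}, in which each jump kills the particle with probability $\epsilon\in(0,1]$. With this dissipation, the stationary probability that a given site of $\Lambda$ is occupied converges as $\Lambda$ exhausts $G$ (Lemma~\ref{lem:balance}). Call the limit $\rho(\epsilon)$.

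\begin{thm}\label{thm:density}
For every such graph $G$ and every sleep rate, $\rho(\epsilon)$ is nonincreasing in $\epsilon$, and
\[
  \rc:=\lim_{\epsilon\downarrow0}\rho(\epsilon)
\]
is the critical density. That is, conservative ARW started from an i.i.d.\ configuration of active particles with mean $\rho$ fixates a.s.\ if $\rho<\rc$ and stays active a.s.\ if $\rho>\rc$.
\end{thm}

The graph need not be amenable or unimodular. Each $\rho(\epsilon)$ is a lower bound on $\rc$, and the value $\rho(1)=\lambda/(1+\lambda)$ is the bound of Stauffer and Taggi \cite{ST18}. Since $\rho(\epsilon)$ is essentially determined by a finite ball, we obtain one half of locality for the critical density.

\begin{cor}\label{cor:lsc}
Let $G_n$ and $G$ be graphs as above. Suppose that for each $R$, the balls of radius $R$ in $G_n$ and $G$ are isomorphic as rooted graphs for all large $n$. Then $\liminf_n\rc(G_n)\geq\rc(G)$.
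\end{cor}

On amenable graphs we also recover the usual form of the conjecture, in which particles are lost only at the boundary. A finite set $\Lambda$ is a \emph{tile} if the vertex set of $G$ is a disjoint union of images of $\Lambda$ under automorphisms. Write $\partial\Lambda$ for the set of sites of $\Lambda$ with a neighbor outside $\Lambda$.

\begin{cor}\label{cor:wired}
Let $\Lambda_n$ be tiles of $G$ with $\abs{\partial\Lambda_n}/\abs{\Lambda_n}\to0$. Then $\E N_{\Lambda_n}\leq\rc\abs{\Lambda_n}$ for all $n$, and $N_{\Lambda_n}/\abs{\Lambda_n}\to\rc$ in $L^1$.
\end{cor}

Such tiles exist in every Cayley graph of an infinite, finitely generated, residually finite amenable group \cite{Wei01}. Besides $\ZZ^d$, this includes groups of exponential and intermediate growth, such as the lamplighter and Grigorchuk groups.

We do not prove upper semicontinuity of $\rc$, and we do not treat sets that fail to tile or the behavior at $\rho=\rc$.

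\subsection{Dissipation and the density conjecture}

Dickman, Mu\~noz, Vespignani, and Zapperi explained self-organized criticality as an ordinary phase transition in disguise \cite{DMVZ00}. Below the critical density of the conservative model, activity dies out and the drive adds mass. Above it, activity persists and dissipation removes mass. The density conjecture is the first test of this explanation. For the abelian sandpile it fails on several families of graphs, and simulations indicate that it fails on $\ZZ^2$ \cite{FLW10}. For ARW it is stated in the surveys \cite{Rol20,LS24}.

On $\ZZ^d$, Rolla, Sidoravicius, and Zindy showed that the conservative model has the same critical density for all ergodic initial configurations of active particles \cite{RSZ19}. Hoffman, Johnson, and Junge proved the density conjecture on $\ZZ$ by embedding the model in a directed percolation process \cite{HJJ24}. Their estimates have since been extended to subintervals of logarithmic length \cite{JJM26}. On the complete graph, the stationary density was found by J\'arai, M\"onch, and Taggi \cite{JMT23}, and the conjecture was proved by Junge, Kaufman, and Meisel \cite{JKM26}. These proofs of the conjecture rely on the order structure of the line or on the symmetry of the complete graph. Theorem~\ref{thm:density} shows that no such geometric input is needed.

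\subsection{Superadditivity for ARW: earlier results and methods}

The work closest to ours is Forien's second proof of the density conjecture on $\ZZ$ \cite{For25}. He shows that for nearest-neighbor walks, the stationary count on an interval of length $n+m+1$ dominates the sum of independent counts on intervals of lengths $n$ and $m$. He also asks whether the extra site can be removed. Corollary~\ref{cor:super} removes it and extends the statement to all graphs and all walks.

His starting point is that $N_P(\sigma)$ increases stochastically when an active particle is added to a configuration of active particles \cite[Lemma~7]{For25}. As in the exact sampling argument of Levine and Liang, one forces the extra particle to walk to the sink before anything else moves. This wakes nobody, since nobody is asleep yet.

The difficulty is that a particle rescued from the sink is not added at the start. It exists only if the stabilization has reached the diverted edge, and by then other particles are asleep. In the presence of sleepers, monotonicity is false. For example, take the directed path $x\to v\to w\to\text{sink}$ with an active particle at $x$ and sleepers at $v$ and $w$. All three particles may be lost, but if the edge $x\to v$ is diverted then at least two survive. On the line, Forien gets around this by toppling from one side to the other. No such order is available on a general graph.

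\subsection{Methods of proof}

We allow the sleepers to be present and use the fact that they are random. A particle is rescued only on an event that is favored by high activity. Conditioning on such an event should leave the system emptier than usual, and hence better able to absorb a particle. We make this precise in the \emph{ghost lemma} (Lemma~\ref{lem:ghost}). It says that the losses caused by an extra particle are stochastically at most those caused by a \emph{ghost}, which walks through the stabilized configuration without disturbing it.

We advance the ghost one jump at a time. This device was used by Hoffman, Johnson, Junge, and Meisel, who showed that forcing a jump does not change the outcome if the rest of the system will visit the site anyway \cite[Section~3]{HJJM25}. We need the comparison to survive conditioning on the outcome of the stabilization. To get it, we fix all randomness except the sleep instructions at the ghost's current site, much as in the weak stabilization of Stauffer and Taggi \cite{ST18}. A real particle passing through the site gives it a fresh chance to hold a sleeper, whereas a ghost leaves the previous decision in place. The previous decision is positively correlated with the event on which we condition, and Harris's inequality \cite{Har60} then gives the right sign.

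To pass from the lemma to the theorems, we place \emph{traps} along edges. A trap swallows particles until it is full and then lets them through. An empty trap of large capacity is a diverted edge, and a full trap is an intact one. Restoring an edge thus amounts to adding particles, which is what the ghost lemma controls.

For Theorem~\ref{thm:density}, we give each site one extra particle and a rarely used trap with a single vacancy. This can only increase activity. If the system stays active, every vacancy is filled, so one particle per site is lost. But the ghost lemma bounds the loss per site by $1+\rho-\rho(\epsilon)$, which is less than $1$ when $\rho<\rho(\epsilon)$.

\subsection{Organization}
Section~\ref{sec:sitewise} sets up the sitewise construction with traps. In Section~\ref{sec:finite} we prove the ghost lemma, Theorem~\ref{thm:divert}, and Corollary~\ref{cor:super}. Section~\ref{sec:transitive} treats transitive graphs.

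\section{The sitewise construction with traps}\label{sec:sitewise}

We use the standard representation of ARW by stacks of instructions \cite[Section~2.2]{Rol20}, with one change of bookkeeping. We list only the jump instructions, and between consecutive jumps we record whether there is at least one sleep instruction. Set $q=\lambda/(1+\lambda)$.

\begin{description}
\item[network] A \emph{network} is a finite set $W=V\sqcup T$ of \emph{sites} $V$ and \emph{traps} $T$, with a stochastic matrix $K$ on $W$. Each trap $g$ has a \emph{capacity} $c(g)\in\NN\cup\{\infty\}$. A trap of infinite capacity is a \emph{sink} and satisfies $K(g,g)=1$. Every other trap has a \emph{successor} $g^+\in V$ with $K(g,g^+)=1$. We require that some sink be accessible from every vertex.

\item[instructions and marks] For $x\in W$, the \emph{instructions} $J_x(1),J_x(2),\ldots$ have law $K(x,\cdot)$. For $x\in V$, the \emph{marks} $\xi_x(0),\xi_x(1),\ldots$ are Bernoulli with parameter $q$. All these variables are independent. The event $\xi_x(i)=1$ means that a sleep instruction lies after the $i$th jump instruction at $x$ and before the next one. For a trap $g$, we set $\xi_g(i)=c(g)$ for all $i$.

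\item[odometers] Fix $\sigma\in\NN^W$, all of whose particles are active. An \emph{odometer} is a function $f\colon W\to\NN$ counting the instructions used at each vertex. It leaves
\[
  n_f(x)=\sigma(x)+\sum_{y\in W}\#\{i\leq f(y)\colon J_y(i)=x\}-f(x)
\]
particles at $x$. We call $f$ \emph{stable at $x$} if $n_f(x)\leq\xi_x(f(x))$, and \emph{stable} if this holds for all $x$.

\item[stabilization] If the current odometer is not stable at $x$, we may \emph{topple} $x$ by increasing $f(x)$ by one. At a site, this is the ARW rule: a particle leaves if it has company or if it is alone and fails to fall asleep. Starting from $f=0$, toppling a.s.\ terminates. Otherwise some vertex would topple infinitely often, and by accessibility some sink would receive infinitely many particles.

\item[least action] A sequence of topplings never exceeds a stable odometer $f$. Indeed, if the current odometer $f'$ satisfies $f'\leq f$ and $f'(x)=f(x)$, then $n_{f'}(x)\leq n_f(x)$, so $x$ cannot be toppled. Hence every order of toppling ends at the same odometer $u=u(\sigma)$, the least stable one. In particular, $u$ can only increase if we add particles, lower marks, or redirect instructions that point to a sink.

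\item[trap contents] Let $h(\sigma)\in\NN^T$ be the restriction of $n_u$ to $T$. Its value at $g$ is the minimum of $c(g)$ and the number of particles that $g$ has received, including initial ones. We call $g$ \emph{full} if this value is $c(g)$. The number of particles left sleeping on $V$ is
\[
  N(\sigma)=\abs{\sigma}-\abs{h(\sigma)},
\]
where $\abs{\cdot}$ denotes the sum of the entries.
\end{description}

A network whose only traps are sinks is ordinary ARW. For such networks we use the exact sampling theorem of Levine and Liang \cite[Theorem~2.1]{LL21} in the following form: for every $\sigma\geq\1$, the stabilization of $\sigma$ has the stationary law of the driven-dissipative chain. The law does not depend on $\sigma$ because the particles in excess of $\1$ are never alone and can be walked to a sink first.

\section{Comparisons on finite networks}\label{sec:finite}

Fix a network and a configuration $\sigma\in\NN^W$. Write
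\[
  h=h(\sigma),\qquad h^y=h(\sigma+\delta_y)\quad\text{for $y\in W$},
\]
all computed from the same instructions and marks. These vectors take only finitely many values. Our first lemma compares an extra particle at a site $w$ with one that has already taken a step from $w$. The weight $a$ is what lets us condition on the first stabilization.

\begin{lemma}[One-step inequality]\label{lem:step}
Let $a\colon\NN^T\to[0,\infty)$ and $b\colon\NN^T\to\mathbb{R}$ be nondecreasing. For every site $w\in V$,
\[
  \E\bigl[a(h)\,b(h^w)\bigr]\leq\sum_{y\in W}K(w,y)\,\E\bigl[a(h)\,b(h^y)\bigr].
\]
\end{lemma}

\begin{proof}
We express both sides in terms of the marks at $w$, which we abbreviate as $\xi_j=\xi_w(j)$.

\emph{Reduction to one site.}
For $j\geq0$, execute the first $j$ instructions at $w$ whether or not particles are available, and then stabilize all other vertices. This produces the least odometer $f_j$ that equals $j$ at $w$ and is stable off $w$. Let $Q_j=n_{f_j}(w)$, which may be negative, and let $H_j$ be the resulting trap contents. These objects do not depend on the marks at $w$, and among the instructions at $w$ they depend only on the first $j$.

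Both $f_j$ and $H_j$ are nondecreasing in $j$. The number of arrivals at $w$ is nondecreasing too, so
\begin{equation}\label{eq:skipfree}
  Q_0\geq0,\qquad Q_{j+1}\geq Q_j-1.
\end{equation}
As $j\to\infty$, the contents of some sink tend to infinity a.s. Since mass is conserved and all counts off $w$ are nonnegative, $Q_j\to-\infty$.

We claim that
\begin{equation}\label{eq:U}
  u(\sigma)=f_U,\qquad\text{where } U=\min\{j\colon Q_j\leq\xi_j\}.
\end{equation}
Write $u=u(\sigma)$. The odometer $f_U$ is stable, so $u\leq f_U$. Conversely, with $j=u(w)$ we have $u\geq f_j$. Hence $Q_j\leq n_u(w)\leq\xi_j$, which gives $j\geq U$ and $u\geq f_U$. This proves \eqref{eq:U}, and so $h=H_U$.

Adding a particle at $w$ raises each $Q_j$ by one and changes nothing else. Therefore
\[
  h^w=H_{U^+},\qquad\text{where } U^+=\min\{j\colon Q_j+1\leq\xi_j\}.
\]

\emph{A particle that has already taken a step.}
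Define
\[
  U^*=\min\{j\geq1\colon Q_j+1\leq\xi_{j-1}\}.
\]
We show that
\begin{equation}\label{eq:splice}
  \sum_{y\in W}K(w,y)\,\E\bigl[a(h)\,b(h^y)\bigr]=\E\bigl[a(H_U)\,b(H_{U^*})\bigr].
\end{equation}
Let $Y=J_w(U+1)$, and let $J'_w$ be the stack at $w$ with this entry deleted. The event $\{U=j\}$ does not involve the instructions at $w$ beyond the $j$th. It follows that $Y$ has law $K(w,\cdot)$ and is independent of the array formed by $J'_w$, the other stacks, and the marks. It also follows that this new array has the same law as the original one. So we may compute the left side of \eqref{eq:splice} by stabilizing $\sigma$ and $\sigma+\delta_Y$ with the new array.

Stabilizing $\sigma$ uses only the first $U$ instructions at $w$, so it again gives $H_U$. Now consider $\sigma+\delta_Y$, which uses at least $U$ instructions at $w$ by monotonicity. For $j\geq U$, the particle at $Y$ and the first $j$ entries of $J'_w$ deliver particles to the same vertices as the first $j+1$ entries of $J_w$. After we execute these $j$ entries and stabilize off $w$, the trap contents are therefore $H_{j+1}$, and there are $Q_{j+1}+1$ particles at $w$.

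By \eqref{eq:U}, applied to the new system, stabilization stops at the least $j\geq U$ with $Q_{j+1}+1\leq\xi_j$. The restriction $j\geq U$ can be dropped, because for $j<U$ we have $Q_{j+1}+1\geq Q_j>\xi_j$. Thus this least $j$ is $U^*-1$, and the trap contents are $H_{U^*}$. This proves \eqref{eq:splice}.

\emph{Comparison.}
Condition on everything except the marks at $w$, and write $\E_w$ for the conditional expectation. The sequences $(Q_j)$ and $(H_j)$ are now fixed. Let $\nu=\min\{j\colon Q_j\leq0\}$. For $\beta\in\{0,1\}^\NN$, put
\[
  \Gamma(\beta_0,\beta_1,\ldots)=\min\{j\geq\nu\colon Q_j+1\leq\beta_{j-\nu}\}.
\]
This function is nonincreasing, and it depends on finitely many coordinates because $Q_j\to-\infty$. For $j<\nu$ we have $Q_j+1\geq2$. Hence, with the convention $\xi_{-1}=0$,
\[
  U^+=\Gamma(\xi_\nu,\xi_{\nu+1},\ldots),\qquad
  U^*=\Gamma(\xi_{\nu-1},\xi_\nu,\ldots).
\]
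Also $U\leq\nu$, and $U$ is a nonincreasing function of $\xi_0,\ldots,\xi_{\nu-1}$. In particular, $U$ and $U^+$ are conditionally independent.

If $\nu\geq1$, then $U^+$ and $U^*$ have the same conditional law. If $\nu=0$, then $U^+\preceq U^*$. In both cases $\E_w b(H_{U^+})\leq\E_w b(H_{U^*})$. Since $a\geq0$,
\begin{align*}
  \E_w\bigl[a(H_U)\,b(H_{U^+})\bigr]
  &=\E_w a(H_U)\;\E_w b(H_{U^+})\\
  &\leq\E_w a(H_U)\;\E_w b(H_{U^*})
  \leq\E_w\bigl[a(H_U)\,b(H_{U^*})\bigr].
\end{align*}
The last step is Harris's inequality \cite{Har60}, which says that two nonincreasing functions of independent Bernoulli variables are nonnegatively correlated. Taking expectations and applying \eqref{eq:splice} completes the proof.
\end{proof}

Now we iterate. The ghost ignores all sleepers, passes through full traps, and stops at the first trap that has room for it.

\begin{lemma}[Ghost lemma]\label{lem:ghost}
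Let $y\in W$, and let $(X_n)_{n\geq0}$ be a Markov chain with transition matrix $K$ and $X_0=y$, independent of the instructions and marks. Let $\tau$ be the first $n\geq0$ such that $X_n$ is a trap that is not full in $h$. For every nondecreasing $b\colon\NN^T\to\mathbb{R}$,
\[
  \E\,b(h^y)\leq\E\,b(h+\delta_{X_\tau}).
\]
\end{lemma}

\begin{proof}
Sinks are never full, so $\tau<\infty$ a.s. Define
\[
  m_n=\E\bigl[b(h+\delta_{X_\tau});\,\tau<n\bigr]+\E\bigl[b(h^{X_n});\,\tau\geq n\bigr].
\]
Then $m_0=\E\,b(h^y)$ and $m_n\to\E\,b(h+\delta_{X_\tau})$. It suffices to show that $m_n\leq m_{n+1}$, which is the inequality
\begin{equation}\label{eq:ghoststep}
  \E\bigl[b(h^{X_n});\,\tau\geq n\bigr]
  \leq\E\bigl[b(h+\delta_{X_n});\,\tau=n\bigr]+\E\bigl[b(h^{X_{n+1}});\,\tau>n\bigr].
\end{equation}
Condition on $X_0,\ldots,X_n$ and write $x=X_n$. The event $\{\tau\geq n\}$ now says that every trap among $X_0,\ldots,X_{n-1}$ is full in $h$. Its indicator is a nondecreasing function $a(h)$.

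If $x$ is a site, then $\tau\neq n$, and \eqref{eq:ghoststep} is Lemma~\ref{lem:step}.

Suppose that $x$ is a trap. We may compute $h^x$ by stabilizing $\sigma$ first and adding the particle afterwards. If $x$ is not full in $h$, the particle stays there, so $h^x=h+\delta_x$. If $x$ is full, one toppling moves the particle to $x^+=X_{n+1}$. The instructions and marks at a trap are constant, so this toppling has no other effect, and $h^x=h^{x^+}$. Thus \eqref{eq:ghoststep} holds with equality.
\end{proof}

We need two consequences. For $\varphi\colon W\to[0,\infty)$, write $\langle\varphi,\cdot\rangle$ for the $\varphi$-weighted sum of the entries of a vector indexed by $W$ or $T$.

\begin{cor}\label{cor:add}
Let $\sigma,\sigma'\in\NN^W$, where particles may be placed at traps as well as at sites.
\begin{enumerate}[(i)]
\item\label{i:count} $N(\sigma)\preceq N(\sigma+\sigma')$.
\item\label{i:weight} If $\varphi\colon W\to[0,\infty)$ satisfies $K\varphi\leq\varphi$, then
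\[
  \E\langle\varphi,h(\sigma+\sigma')\rangle\leq\E\langle\varphi,h(\sigma)\rangle+\langle\varphi,\sigma'\rangle.
\]
\end{enumerate}
\end{cor}

\begin{proof}
By induction we may take $\sigma'=\delta_y$. Applying Lemma~\ref{lem:ghost} to nondecreasing functions of $\abs{h}$ gives $\abs{h^y}\preceq\abs{h}+1$, which is \ref{i:count}.

For \ref{i:weight}, take $b=\langle\varphi,\cdot\rangle$. Given $h$, the process $\varphi(X_n)$ is a nonnegative supermartingale and $\tau$ is a stopping time. Hence $\E\varphi(X_\tau)\leq\varphi(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divert}]
Form a network with sites $V$, one sink, and for each $y\in V$ a trap $g_y$ with capacity $c=\abs{\sigma}$ and successor $y$. For $x,y\in V$, set
\[
  K(x,y)=P'(x,y),\qquad K(x,g_y)=P(x,y)-P'(x,y),
\]
and send the remaining probability to the sink.

Starting from $\sigma$, no trap ever topples, so $N(\sigma)$ is distributed as $N_{P'}(\sigma)$. Starting from $\sigma+c\sum_y\delta_{g_y}$, every particle sent to $g_y$ is passed on to $y$, so the number of sleepers is distributed as $N_P(\sigma)$. Now apply Corollary~\ref{cor:add}\ref{i:count}.
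\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:super}]
On $\Lambda$, let $P'(x,y)=P(x,y)$ if $x$ and $y$ lie in the same $\Lambda_i$, and let $P'(x,y)=0$ otherwise. Under $P'$ the sets $\Lambda_i$ stabilize independently, and the remaining sites contribute a nonnegative number of sleepers. Apply Theorem~\ref{thm:divert} with $\sigma=\1$.
\end{proof}

\section{The density conjecture on transitive graphs}\label{sec:transitive}

From now on, $G$ is as in Theorem~\ref{thm:density}, with vertex set $V$ and a fixed vertex $o$. The matrix $P$ is that of simple random walk, and it is symmetric because $G$ is regular.

We couple all dissipation rates. Each instruction is \emph{aimed} at a uniformly random neighbor and carries an independent \emph{label}, uniform on $(0,1)$. In the \emph{$\epsilon$-system} on a finite set $\Lambda$, an instruction sends its particle to the sink if its label is less than $\epsilon$ or if it is aimed outside $\Lambda$. For $\epsilon\in[0,1]$, let $u^\epsilon_{\Lambda,\sigma}$ be the stabilizing odometer, extended by zero off $\Lambda$, and let $S^\epsilon_{\Lambda,\sigma}$ be the final set of sleepers. Initial configurations are always independent of the instructions, labels, and marks.

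By least action, $u^\epsilon_{\Lambda,\sigma}$ is nondecreasing in $\Lambda$ and $\sigma$ and nonincreasing in $\epsilon$. Set $u^\epsilon_\sigma=\sup_\Lambda u^\epsilon_{\Lambda,\sigma}$. Stabilizing a finite set uses finitely many labels, so $u^\epsilon_{\Lambda,\sigma}=u^0_{\Lambda,\sigma}$ for all sufficiently small $\epsilon$. Consequently
\begin{equation}\label{eq:epslimit}
  u^\epsilon_\sigma\uparrow u^0_\sigma\qquad\text{as $\epsilon\downarrow0$.}
\end{equation}

As usual, we identify fixation with finiteness of $u^0_\sigma$; see \cite{Rol20,ST18} for the relation to the continuous-time process. If $u^0_\sigma$ is infinite at one site, then that site sends infinitely many particles to each neighbor, so a.s.\ $u^0_\sigma$ is infinite everywhere. For i.i.d.\ $\sigma$ this is an automorphism-invariant event of an i.i.d.\ field on an infinite transitive graph. Its probability is therefore $0$ or $1$.

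By \eqref{eq:U}, whether the $i$th instruction at $x$ is used does not depend on its aim or label. This gives Wald's identity. For any of the stabilizing odometers $u$ in this section, any site $y$, and any interval $I\subseteq(0,1)$ of length $\abs{I}$,
\begin{equation}\label{eq:wald}
  \E\,\#\{\text{instructions used by $u$, aimed at $y$, with label in $I$}\}
  =\abs{I}\sum_xP(x,y)\,\E u(x).
\end{equation}

\begin{lemma}\label{lem:balance}
Let $\epsilon\in(0,1]$, and let $\sigma$ be i.i.d.\ with mean $m<\infty$.
\begin{enumerate}[(i)]
\item\label{i:moments} $\epsilon\,\E u^\epsilon_\sigma(o)\leq m$. If $\sigma\leq M$, then $\E\bigl[(\epsilon u^\epsilon_\sigma(o))^2\bigr]\leq M^2+2M$.
\item\label{i:balance} As $\Lambda\uparrow V$, the indicator of $\{o\in S^\epsilon_{\Lambda,\sigma}\}$ converges a.s. If $\sigma\geq\1$, the mean $\rho(\epsilon)$ of the limit does not depend on $\sigma$, and
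\[
  \epsilon\,\E u^\epsilon_\sigma(o)=m-\rho(\epsilon).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Setting all marks to zero increases the odometer. The particles then perform independent killed random walks. Thus $u^\epsilon_\sigma(o)\preceq Z$, where $Z$ is the total number of visits to $o$ by independent walks started from $\sigma$ and killed with probability $\epsilon$ at each step. Since
\[
  \sum_x\sum_{n\geq0}(1-\epsilon)^nP^n(x,o)=1/\epsilon,
\]
we have $\E Z=m/\epsilon$. By the Markov property, the number $Y$ of visits by a single walk satisfies $\E Y^2\leq(2/\epsilon)\E Y$. If $\sigma\leq M$, it follows that $\E Z^2\leq(M/\epsilon)^2+2M/\epsilon^2$. This proves \ref{i:moments}.

In particular, $u^\epsilon_\sigma$ is finite. So for large $\Lambda$ it agrees with $u^\epsilon_{\Lambda,\sigma}$ at $o$ and its neighbors, and these values determine the final state of $o$. If $\sigma\geq\1$, then $S^\epsilon_{\Lambda,\sigma}$ has the stationary law on $\Lambda$ by exact sampling, so the limiting mean is $\rho(\epsilon)$. The final number of particles at $o$ is $\sigma(o)$ plus arrivals minus departures. Taking expectations with \eqref{eq:wald} and transitivity gives
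\[
  \rho(\epsilon)=m+(1-\epsilon)\E u^\epsilon_\sigma(o)-\E u^\epsilon_\sigma(o).\qedhere
\]
\end{proof}

The next proposition collects what we need from the ghost lemma.

\begin{prop}\label{prop:three}
Let $0<\delta\leq\epsilon\leq1$, and let $\eta$ be i.i.d.\ with mean $\rho<\infty$. Let $F_{\delta,\epsilon}$ be the event that $u^\delta_\eta$ uses some instruction that is aimed at $o$ and has label in $[\delta,\epsilon)$. Then
\begin{align}
  \rho(\epsilon)&\leq\rho(\delta),\label{eq:mono}\\
  \P(F_{\delta,\epsilon})&\leq1+\rho-\rho(\epsilon),\label{eq:vacancy}\\
  \epsilon\,\E u^\epsilon_\eta(o)&\geq\rho-\rho(\epsilon).\label{eq:loss}
\end{align}
\end{prop}

\subsection{Proof of Theorem~\ref{thm:density} given Proposition~\ref{prop:three}}

By \eqref{eq:mono}, the limit $\rc=\lim_{\epsilon\downarrow0}\rho(\epsilon)$ exists and equals $\sup_\epsilon\rho(\epsilon)$. Let $\eta$ be i.i.d.\ with mean $\rho$.

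Suppose that $\rho<\rc$, and fix $\epsilon$ with $\rho(\epsilon)>\rho$. Assume for contradiction that $u^0_\eta\equiv\infty$ a.s. Almost surely, some instruction at a neighbor of $o$ is aimed at $o$ and has label in $(0,\epsilon)$. For all small $\delta$, its label is at least $\delta$, and by \eqref{eq:epslimit} it is used by $u^\delta_\eta$. Hence $\P(F_{\delta,\epsilon})\to1$ as $\delta\downarrow0$, contradicting \eqref{eq:vacancy}. By the zero-one law, the system fixates a.s.

Suppose that $\rho>\rc$. Removing particles only decreases the odometer, so after truncating $\eta$ we may assume that $\eta\leq M$ and still $\gamma:=\rho-\rc>0$. By \eqref{eq:loss}, Lemma~\ref{lem:balance}\ref{i:moments}, and the Paley--Zygmund inequality,
\[
  \P\Bigl(u^0_\eta(o)\geq\frac{\gamma}{2\epsilon}\Bigr)
  \geq\P\Bigl(\epsilon u^\epsilon_\eta(o)\geq\frac\gamma2\Bigr)
  \geq\frac{\gamma^2}{4(M^2+2M)}
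\]
for every $\epsilon\in(0,1]$. Letting $\epsilon\downarrow0$ shows that $\P(u^0_\eta(o)=\infty)>0$. By the zero-one law, the system stays active a.s.\qed

\subsection{Proofs of Proposition~\ref{prop:three} and Corollary~\ref{cor:lsc}}

We apply Corollary~\ref{cor:add}\ref{i:weight} with a weight that localizes the losses near $o$. This weight is what lets us dispense with amenability. For $\delta\in(0,1]$, define
\[
  \varphi_\delta(x)=\delta\sum_{n\geq0}(1-\delta)^nP^{n+1}(x,o).
\]
This is the probability that a walk from $x$, killed with probability $\delta$ at each step, dies on a step aimed at $o$. By symmetry of $P$ and a first-step decomposition,
\begin{equation}\label{eq:phi}
  \sum_x\varphi_\delta(x)=1,\qquad
  \varphi_\delta(x)=\sum_yP(x,y)\bigl(\delta\1\{y=o\}+(1-\delta)\varphi_\delta(y)\bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
Fix a finite set $\Lambda\ni o$ and a configuration $\sigma$ on $\Lambda$. Form a network with sites $\Lambda$, two sinks $z_o$ and $z$, and for each $y\in\Lambda$ a trap $g_y$ with successor $y$ and capacity $c=\abs{\sigma}+1$. An instruction aimed outside $\Lambda$ goes to $z$. An instruction aimed at $y\in\Lambda$ goes
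\begin{itemize}
\item to $z_o$ if its label is less than $\delta$ and $y=o$;
\item to $z$ if its label is less than $\delta$ and $y\neq o$;
\item to $g_y$ if its label is in $[\delta,\epsilon)$;
\item to $y$ if its label is at least $\epsilon$.
\end{itemize}
Set $\varphi(z_o)=1$, $\varphi(z)=0$, and $\varphi(y)=\varphi(g_y)=\varphi_\delta(y)$ for $y\in\Lambda$. Then $K\varphi\leq\varphi$ by \eqref{eq:phi}.

For $v\in\{0,1\}$, let $h_v$ be the final trap contents when we start from $\sigma$ together with $c-v$ particles in each $g_y$. Thus each of these traps starts with $v$ vacancies. Let $A_v(y)=h_v(g_y)-(c-v)$ be the number of vacancies at $g_y$ that get filled. Corollary~\ref{cor:add}\ref{i:weight} gives
\begin{equation}\label{eq:compare}
  \E h_v(z_o)+\sum_{y\in\Lambda}\varphi_\delta(y)\,\E A_v(y)\leq\E\langle\varphi,h(\sigma)\rangle.
\end{equation}

Now let $\sigma$ be the restriction to $\Lambda$ of an i.i.d.\ configuration that is at least $\1$ and has mean $m<\infty$. We apply \eqref{eq:compare} conditionally on $\sigma$ and average. When the traps start empty they never topple, so the odometer on $\Lambda$ is $u^\epsilon_{\Lambda,\sigma}\leq u^\epsilon_\sigma$. By \eqref{eq:wald}, \eqref{eq:phi}, and Lemma~\ref{lem:balance}\ref{i:balance}, the right side of \eqref{eq:compare} is at most
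\[
  \Bigl(\delta+(\epsilon-\delta)\sum_y\varphi_\delta(y)\Bigr)\E u^\epsilon_\sigma(o)
  =\epsilon\,\E u^\epsilon_\sigma(o)=m-\rho(\epsilon).
\]
Thus
\begin{equation}\label{eq:master}
  \E h_v(z_o)+\sum_{y\in\Lambda}\varphi_\delta(y)\,\E A_v(y)\leq m-\rho(\epsilon).
\end{equation}

To prove \eqref{eq:mono}, take $v=0$ and $\sigma=\1$. The traps pass on every particle, so the odometer on $\Lambda$ is $u^\delta_{\Lambda,\1}$. By \eqref{eq:wald} and monotone convergence, as $\Lambda\uparrow V$ we have
\[
  \E h_0(z_o)\to\delta\,\E u^\delta_{\1}(o)=1-\rho(\delta).
\]
So \eqref{eq:master} gives $1-\rho(\delta)\leq1-\rho(\epsilon)$.

To prove \eqref{eq:vacancy}, take $v=1$ and $\sigma=\eta+\1$. Let $f$ be the restriction to $\Lambda$ of the resulting odometer. The trap $g_y$ withholds at most one particle from $y$, and $y$ starts with one extra particle. Hence, in the $\delta$-system started from $\eta$, the odometer $f$ leaves at most as many particles at each site as it does in the network. So $f$ is stable for that system, and $f\geq u^\delta_{\Lambda,\eta}$ by least action.

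It follows that $A_1(y)=1$ whenever $u^\delta_{\Lambda,\eta}$ uses an instruction that is aimed at $y$ and has label in $[\delta,\epsilon)$. As $\Lambda\uparrow V$, the probability of this event increases to $\P(F_{\delta,\epsilon})$ for each $y$, by transitivity. Since $\sum_y\varphi_\delta(y)=1$, the bound \eqref{eq:master} with $m=1+\rho$ yields \eqref{eq:vacancy}.

To prove \eqref{eq:loss}, use the same network with $\delta=\epsilon$, so that the traps $g_y$ receive nothing. Apply Corollary~\ref{cor:add}\ref{i:weight} to $\eta$ and $\eta+\1$ on $\Lambda$. The added particles have total weight at most $1$, so the expected content of $z_o$ increases by at most $1$. Letting $\Lambda\uparrow V$ and using \eqref{eq:wald} gives
\[
  \epsilon\,\E u^\epsilon_{\eta+\1}(o)\leq\epsilon\,\E u^\epsilon_\eta(o)+1.
\]
The left side equals $1+\rho-\rho(\epsilon)$ by Lemma~\ref{lem:balance}\ref{i:balance}.
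\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lsc}]
Fix $\epsilon\in(0,1)$. Let $B$ be the ball of radius $R\geq1$ around $o$, and set
\[
  m_R=\epsilon\sum_xP(x,o)\,\E u^\epsilon_{B,\1}(x).
\]
This quantity depends only on the rooted ball, $\epsilon$, and $\lambda$. We claim that
\begin{equation}\label{eq:local}
  m_R\leq1-\rho(\epsilon)\leq m_R+(1-\epsilon)^{R-1}/\epsilon.
\end{equation}
The first inequality follows from $u^\epsilon_{B,\1}\leq u^\epsilon_{\1}$ and Lemma~\ref{lem:balance}\ref{i:balance}.

For the second, take the network above on a finite set $\Lambda\supseteq B$, with $\delta=\epsilon$ and $\sigma=\1$. Modify it so that each surviving jump between $B$ and $\Lambda\setminus B$, in either direction, passes through the trap of its target. We still have $K\varphi\leq\varphi$.

If the traps start empty, the odometer on $B$ is $u^\epsilon_{B,\1}$, so the expected content of $z_o$ is $m_R$. In this case $g_y$ receives particles only if $\dist(o,y)\geq R$, and its expected content is at most $1/\epsilon$ by \eqref{eq:wald} and Lemma~\ref{lem:balance}\ref{i:moments}. If the traps start full, the expected content of $z_o$ tends to $1-\rho(\epsilon)$ as $\Lambda\uparrow V$. Since
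\[
  \sum_{y\colon\dist(o,y)\geq R}\varphi_\epsilon(y)\leq(1-\epsilon)^{R-1},
\]
the bound \eqref{eq:compare} with $v=0$, which holds for this network as well, gives \eqref{eq:local}.

By \eqref{eq:local}, $\rho(\epsilon;G_n)\to\rho(\epsilon;G)$ for each $\epsilon\in(0,1)$. Theorem~\ref{thm:density} then gives $\liminf_n\rc(G_n)\geq\rho(\epsilon;G)$, and we let $\epsilon\downarrow0$.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:wired}}

Write $N^\epsilon_\Lambda=\abs{S^\epsilon_{\Lambda,\1}}$, so that $N^0_\Lambda$ has the law of $N_\Lambda$. We first show that for fixed $\epsilon>0$,
\begin{equation}\label{eq:lln}
  N^\epsilon_{\Lambda_n}/\abs{\Lambda_n}\to\rho(\epsilon)\quad\text{in $L^1$.}
\end{equation}
Let $B(x,R)$ be the ball of radius $R$ around $x$, and let $I_R(x)$ be the indicator of $\{x\in S^\epsilon_{B(x,R),\1}\}$. Let $e_R$ be the probability that $u^\epsilon_{B(x,R),\1}$ and $u^\epsilon_{\1}$ differ at $x$ or at one of its neighbors. Then $e_R\to0$ and $\E I_R(x)\to\rho(\epsilon)$ as $R\to\infty$.

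For any $\Lambda\supseteq B(x,R)$, the odometer $u^\epsilon_{\Lambda,\1}$ lies between these two odometers. So the indicator of $\{x\in S^\epsilon_{\Lambda,\1}\}$ equals $I_R(x)$ with probability at least $1-e_R$. For fixed $R$, all but $o(\abs{\Lambda_n})$ sites of $\Lambda_n$ satisfy $B(x,R)\subseteq\Lambda_n$. Moreover, $I_R(x)$ and $I_R(y)$ are independent when $\dist(x,y)>2R$, so the average of $I_R$ over $\Lambda_n$ has vanishing variance. Letting $n\to\infty$ and then $R\to\infty$ proves \eqref{eq:lln}.

Now fix a tile $\Lambda$ and a tiling of $G$ by its images. The images contained in $\Lambda_n$ cover all but $o(\abs{\Lambda_n})$ of its sites. Corollary~\ref{cor:super}, applied to the matrix $(1-\epsilon)P$, gives
\[
  \E N^\epsilon_{\Lambda_n}\geq(1-o(1))\,\frac{\abs{\Lambda_n}}{\abs{\Lambda}}\,\E N^\epsilon_\Lambda.
\]
By \eqref{eq:lln}, we obtain $\E N^\epsilon_\Lambda\leq\rho(\epsilon)\abs{\Lambda}\leq\rc\abs{\Lambda}$. Since $N^\epsilon_\Lambda\to N^0_\Lambda$ a.s.\ as $\epsilon\downarrow0$, it follows that $\E N_\Lambda\leq\rc\abs{\Lambda}$. This applies in particular to each $\Lambda_n$.

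Finally, Theorem~\ref{thm:divert} gives $N^\epsilon_{\Lambda_n}\preceq N_{\Lambda_n}$. Together with \eqref{eq:lln}, this shows that
\[
  \limsup_{n\to\infty}\E\Bigl(\rc-\frac{N_{\Lambda_n}}{\abs{\Lambda_n}}\Bigr)_+\leq\rc-\rho(\epsilon)
\]
for every $\epsilon>0$, so the left side is zero. The mean of $N_{\Lambda_n}/\abs{\Lambda_n}$ is at most $\rc$, so its expected excess over $\rc$ is no larger than its expected deficit. Hence $N_{\Lambda_n}/\abs{\Lambda_n}\to\rc$ in $L^1$.\qed

\end{document}
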